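\documentclass{amsart}
\usepackage{amssymb,amscd}
\allowdisplaybreaks
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\newtheorem{diagram}[subsubsection]{Diagram}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\def\pf{\medskip\noindent\underline{Proof.}\ }
\def\rtb{\hfill$\Box$\medskip}
\def\Zset{{\mathbb Z}}
\def\Rset{{\mathbb R}}
\def\Qset{{\mathbb Q}}
\def\Cset{{\mathbb C}}
\def\Tor{{\mathbb T}}
\def\bi{{\mathbf i}}
\def\fg{{\mathfrak g}}
\def\sB{{\mathsf B}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\eps{\epsilon}
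\def\tq{\tilde{q}}

\begin{document}
\title{The two-loop line of the Kontsevich integral and knot concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lines of the Kontsevich integral have poles at the roots of the Alexander
polynomial. We prove that at a simple root on the unit circle the leading pole of
the two-loop line, evaluated with $sl_2$, is an invariant of topological
concordance. This comes from a theorem on representations: the arc of
$SU(2)$-representations which leaves the abelian locus at such a root extends over
the exterior of every locally flat concordance. Consequently a factor of the
$A$-polynomial is shared by the whole topological concordance class. If the arc
lies on the canonical component of a hyperbolic knot, then that knot has the least
volume in its class. The proof uses a finite-dimensional substitute for the
anti-self-duality equation which requires only Poincar\'e duality.
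\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Rozansky conjectured \cite{Ro2}, and Kricker proved \cite{Kr}, that the Kontsevich
integral of a knot $K$ splits into ``lines''. Each line beyond the first is a finite
combination of trivalent graphs, whose edges carry rational functions with the
Alexander polynomial $\Delta_K$ as denominator. The first line is $\Delta_K$ itself,
and it has a four-dimensional meaning through the Fox--Milnor condition. It is
natural to ask if the next line has one. Bar-Natan and van der Veen have expressed the hope
that it might obstruct a knot from being ribbon \cite{BV1,BV3}. On the other hand, Ng
showed that the Arf invariant is the only concordance invariant of finite type
\cite{Ng}, so no single Taylor coefficient of a line will do.

We show that the two-loop line carries concordance invariants, and that they are
found at its poles. Throughout, concordances are topological and locally flat.

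The $sl_2$ weight system takes the two-loop line to the first correction term in
the Melvin--Morton--Rozansky expansion of the coloured Jones function \cite{Ro1}.
Suitably normalised, this term is $\rho_K(t)/\Delta_K(t)^2$, where $\rho_K$ is the
Laurent polynomial called $\rho_1$ in \cite{BV1,BV2}. We use only the explicit formula of
\cite{BV1} for this polynomial, which is recalled in Section \ref{polysect}.

\begin{definition}
If $a$ is a simple root of $\Delta_K$, let
\[
s_K(a)=\frac{\rho_K(a)}{\big(a\,\Delta_K'(a)\big)^2}.
\]
This is the coefficient of the double pole of $\rho_K/\Delta_K^2$ at $a$, in the
variable $\log t$.
\end{definition}

\begin{theorem}\label{mainthm}
Let $K$ and $J$ be topologically concordant knots. Let $f$ be an irreducible rational
polynomial which has a root on the unit circle and divides each of $\Delta_K$ and
$\Delta_J$ exactly once. Then
\[
s_K(a)=s_J(a)\qquad\text{for every root $a$ of $f$.}
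\]
In particular, if $\Delta_K=\Delta_J$ is irreducible and has a root on the unit circle,
then $\rho_K\equiv\rho_J$ modulo $\Delta_K$.
\end{theorem}

\begin{remark}
The number $s_K(a)$ is not an invariant of algebraic concordance. Ohtsuki's formula
for knots of genus one \cite{Oh} shows that it takes infinitely many values on
knots with a given Seifert matrix.
\end{remark}

Behind this lies a stronger statement. Let $a$ be a simple root of $\Delta_K$ on the unit
circle. Frohman and Klassen showed that an arc of non-abelian
$SU(2)$-representations of the knot group leaves the abelian representations at $a$
\cite{FK}. Call it the {\bf arc of $K$ at $a$}.

\begin{theorem}[Extension theorem]\label{extthm}
Let $W$ be the exterior of a topological concordance from $K$ to any knot $J$, and let
$a$ be a simple root of $\Delta_K$ on the unit circle.
\begin{enumerate}
\item Every representation on an initial segment of the arc of $K$ at $a$ extends
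to a homomorphism $\pi_1W\to SU(2)$.
\item If $a$ is also a simple root of $\Delta_J$, then initial segments of the arcs
of $K$ and $J$ at $a$ have the same restrictions to the peripheral subgroup.
\end{enumerate}
\end{theorem}

The arc lies on a one-dimensional component of the $SL_2(\Cset)$ character variety of
$K$ \cite{HPS}. Let $\cX_a$ be the union of that component and its Galois conjugates.

\begin{corollary}\label{Acor}
With $K$, $J$, $W$ and $a$ as in Theorem \ref{extthm}, all but finitely many characters
in $\cX_a$ extend over $W$. The factor of the $A$-polynomial of $K$ which comes from $\cX_a$ is not
the abelian factor, and it divides the $A$-polynomial of $J$.
\end{corollary}

For instance, every knot which is topologically concordant to the $(p,q)$ torus knot
shares a non-abelian factor of its $A$-polynomial, and so has $pq$ as a boundary
slope \cite{CCGLS}.

Write $\mathrm{vol}(J)$ for the sum of the volumes of the hyperbolic pieces of the
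exterior of $J$.

\begin{corollary}\label{volcor}
Let $K$ be a hyperbolic knot. Suppose that $\cX_a$ contains the character of a lift
of the holonomy representation, for some simple root $a$ of $\Delta_K$ on the unit
circle. Then:
\begin{enumerate}
\item the group of $K$ injects into the group of every topological concordance
starting at $K$;
\item $\mathrm{vol}(K)\leq \mathrm{vol}(J)$ for every knot $J$ topologically concordant to $K$.
\end{enumerate}
A topological concordance class contains only finitely many knots $K$ of this kind.
\end{corollary}

The hypothesis holds whenever such a root exists and the irreducible characters
form a single curve. The twist knots $5_2,7_2,9_2,\ldots$ are examples \cite{MPL}.

Statements of this type were known in two settings. For {\it ribbon} concordances,
Gordon proved that the group of the smaller knot injects \cite{Go}, and its
representations extend \cite{DLVW}. For {\it smooth} concordances starting at a
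torus knot, Daemi and Scaduto extended the traceless $SU(2)$-representations
\cite{DS}, and Imori extended all of them \cite{Im}; see also \cite{DISST}. These last
results use singular instanton homology. The theorems above need no ribbon
structure and no smooth structure.

Several ideas are borrowed. Doubling the concordance is the device of \cite{DS}.
Imposing half of the flatness equation is the idea of anti-self-duality. Its
finite-dimensional form, with a quadratic form for which the obstruction is
isotropic, is modelled on work of Borisov--Joyce \cite{BJ} and Oh--Thomas \cite{OT}.
The final count of boundary points is in the manner of Donaldson \cite{Do}. That the
poles of the lines should see non-abelian representations is an expectation going
back to Rozansky; see \cite{Ga}. We claim no novelty for that principle, and prove the instance we
need as Theorem \ref{slopethm}.

\section{The outline}

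\subsection{The arc at a simple root}

Let $E$ be the exterior of $K$, with meridian $\mu$ and longitude $\lambda$. Put
$\bi=\mathrm{diag}(i,-i)\in su(2)$. We need the arc in the following precise form.

\begin{lemma}\label{arclem}
Let $a=e^{2i\theta_0}$ be a simple root of $\Delta_K$, with $0<\theta_0<\pi$. There is a
real analytic family of representations $\alpha_z:\pi_1E\to SU(2)$, for $z$ in a disc
about $0\in\Cset$, with the following properties.
\begin{enumerate}
\item The representation $\alpha_z$ is abelian only for $z=0$. Conjugation by $e^{\bi\eta}$ takes
$\alpha_z$ to $\alpha_{e^{2i\eta}z}$.
\item With $r=|z|^2$ we have $\alpha_z(\mu)=e^{\bi\theta(r)}$ and
$\alpha_z(\lambda)=e^{\bi\varphi(r)}$. The functions $\theta,\varphi$ are analytic, with
$\theta(0)=\theta_0$, $\varphi(0)=0$ and $\varphi'(0)\neq0$.
\item Every non-abelian representation near $\alpha_0$ which is diagonal on $\mu$ is
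some $\alpha_z$.
\end{enumerate}
\end{lemma}

We write $P(r)=(\theta(r),\varphi(r))$, and shrink the disc so that $\varphi$ is injective.

\subsection{The master diagram}

\begin{diagram}\label{master}
\[
\begin{CD}
\left\{\begin{array}{c}\text{Knots having $a$}\\ \text{as a simple root}\end{array}\right\}
@>{P}>>
\left\{\begin{array}{c}\text{Germs of arcs}\\ \text{in the $(\theta,\varphi)$-plane}\end{array}\right\}\\
@V{\rho/\Delta^2}VV @VV{2\,d\theta/d\varphi}V\\
\Qset(t) @>{\text{double pole at $a$}}>> \Cset
\end{CD}
\]
\end{diagram}

Section \ref{arcsect} proves Lemma \ref{arclem} and shows that the square commutes.
Sections \ref{latsect}--\ref{extsect} show that the top arrow is constant on
concordance classes, as follows.

Double the concordance, so that it runs from $K$ to $K$. Consider lattice
connections on the exterior $X$ of the double which equal $\alpha_z$ at one end
and $\alpha_{z'}$ at the other. Because both ends lie on the same arc, the cup square
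of the curvature vanishes to leading order. So a connection which is almost flat,
and whose curvature lies in a subspace on which the cup square is negative, is flat. By
Poincar\'e duality, this condition imposes two equations fewer than there are
unknowns. The circle acts on the solutions with exactly one fixed point. A closed
surface has no such action, and it follows that the solutions cannot all have $z=0$.

\subsection{A conjecture}

We do not treat multiple roots of $\Delta_K$, nor factors with no root on the unit circle.
We also use only $SU(2)$. The same method with $SU(3)$ should see the full two-loop
polynomial $\Theta_K(t_1,t_2)$ of \cite{Oh}.

\begin{conjecture}
Let $K$ and $J$ be concordant knots with the same irreducible Alexander polynomial
$\Delta$. Then $\Theta_K(a,b)=\Theta_J(a,b)$ for all roots $a,b$ of $\Delta$ on the
unit circle.
\end{conjecture}

\subsection{Notation and conventions}

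We normalise $\Delta_K$ by $\Delta_K(1)=1$ and $\Delta_K(t)=\Delta_K(t^{-1})$. Its roots are
different from $\pm1$. The Lie algebra $\fg=su(2)$ has the invariant inner product
with $|\bi|=1$. Under $\alpha_0$ it splits as $\Rset\oplus\Cset_a$, where $\mu$ acts on
$\Cset_a$ by $a$. By {\it the circle} we mean the diagonal subgroup of $SU(2)$ modulo
$\pm1$, acting by conjugation. Dimensions are real unless stated otherwise.

\section{The pole of the two-loop line}\label{arcsect}

\subsection{The polynomial}\label{polysect}

Draw $K$ as a long knot running upwards, with both strands pointing upwards at each
of its $n$ crossings. Number the edges $1,\ldots,2n+1$ along the knot, and write
$k^+=k+1$. A crossing is a triple $c=(\eps,i,j)$, where $\eps$ is the sign, $i$ is the
incoming upper edge and $j$ is the incoming lower edge. Define a square matrix $\sB(t)$ by
\[
(\sB p)_i=p_i-t^{\eps}p_{i^+}+(t^{\eps}-1)p_{j^+},\qquad
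(\sB p)_j=p_j-p_{j^+},\qquad (\sB p)_{2n+1}=p_{2n+1}.
\]
Its determinant is $\Delta_K(t)$ up to a unit. Let $(g_{kl})$ be its inverse, and let $m_k$
be the rotation number of the edge $k$. The formula of \cite{BV1} is
\begin{equation}\label{rhoeqn}
\frac{\rho_K}{\Delta_K^2}=
\sum_c \eps\Big(g_{ji}(g_{j^+j}+g_{jj^+}-g_{ij})-g_{ii}(g_{jj^+}-1)-\tfrac12\Big)
-\sum_k m_k\big(g_{kk}-\tfrac12\big).
\end{equation}

Viewing the diagram from beneath gives a Wirtinger presentation of $\pi_1E$. It has a
meridian $x_k$ for each edge, and relations
\[
x_{j^+}=x_j,\qquad x_i=x_j^{\eps}x_{i^+}x_j^{-\eps}.
\]
These imply $x_1=x_{2n+1}$. We take this element as $\mu$, and put
$\lambda=\big(\prod_c x_j^{\eps}\big)\mu^{-\sum\eps}$, the product being in order of
increasing $i$.

\subsection{Two identities}

Fix a simple root $a$ on the unit circle. Then $\sB(a)$ has corank one. Let $u\neq0$
satisfy $\sB(a)u=0$, so that
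\begin{equation}\label{ueqn}
u_{j^+}=u_j,\qquad u_i-u_j=a^{\eps}(u_{i^+}-u_j),\qquad u_{2n+1}=0.
\end{equation}

The affine maps $\omega\mapsto \bar u_k+a^{-1}(\omega-\bar u_k)$ satisfy the Wirtinger
relations. Hence $u_1=0$. Also the regions of the diagram can be labelled by numbers
$\omega_R$, vanishing on the leftmost region, so that
\[
\omega_{L(k)}-\bar u_k=a^{-1}(\omega_{R(k)}-\bar u_k),
\]
where $L(k)$ and $R(k)$ are the regions to the left and right of the edge $k$. Put
$v_k=\omega_{L(k)}-\bar u_k$. At a crossing, put $y_k=\omega_{L(k)}-\bar u_j$ for each of the four
edges. Reading off the regions gives
\begin{equation}\label{yeqn}
(y_i,y_j,y_{i^+},y_{j^+})=
\begin{cases}
(v_{j^+},\,v_j,\,av_{j^+},\,v_{j^+}) & \text{if }\eps=1,\\
(av_j,\,v_j,\,v_j,\,v_{j^+}) & \text{if }\eps=-1.
\end{cases}
\end{equation}
In both cases $y_i=a^{-\eps}y_{i^+}$. This, and a comparison of $L(j)$ with $L(j^+)$
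across the upper strand, give
\begin{equation}\label{veqn}
v_{i^+}=a^{\eps}v_i,\qquad v_{j^+}=v_j+(1-a^{\eps})v_i,\qquad v_1=0.
\end{equation}
These equations say that $v\,\sB(a)=0$. If $v$ were zero then all the labels would vanish, and so would $u$.
Thus $v$ spans the left kernel.

At each crossing write $D=u_i-u_j$ and $Q_c=-\eps\, u_jv_iD\,(v_j+v_{j^+})$. Define
\begin{align*}
\Pi&=\sum_c\eps\, v_iD, & Q&=\sum_cQ_c,\\
\Lambda&=\sum_c\bar u_j(u_i-u_{i^+}), & \Xi&=\sum_c(1-a^{-\eps})\,\bar u_jv_iD^2 .
\end{align*}
By \eqref{ueqn}, $v\,\sB'(a)u=-\Pi/a$. Since the root is simple, $\Pi\neq0$.

\begin{lemma}\label{idlem}
$\Xi=(1-a)Q$ and $\Lambda=-(1-a)\Pi$.
\end{lemma}

\pf For a function $h$ on the edges put $\partial_ch=h_i+h_j-h_{i^+}-h_{j^+}$. If $h$
vanishes on the first and last edges, then $\sum_c\partial_ch=0$. Applying this to
$\omega_{L}h$ gives
\begin{equation}\label{partseqn}
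\sum_c\bar u_j\,\partial_ch=-\sum_c\partial_c(yh).
\end{equation}
Substitution of \eqref{ueqn}, \eqref{yeqn} and \eqref{veqn} gives, for either sign,
\begin{align*}
\partial_c(uv)&=0,\\
\partial_c(u^2v)&=(1-a^{-\eps})v_iD^2,\\
\partial_c(u^2v^2)&=2(1-a^{\eps})\,u_jv_i\,(u_iv_i-u_jv_{j^+}),\\
-\partial_c(yu^2v)&=(1-a)\big(Q_c-\tfrac12\partial_c(u^2v^2)\big),\\
-\partial_c(yu)&=(1-a)\big(-\eps\, v_iD+\eps(u_iv_i-u_jv_{j^+})\big).
\end{align*}
The first identity is now \eqref{partseqn} with $h=u^2v$.

The second is \eqref{partseqn} with $h=u$, provided that
$\sum_c\eps(u_iv_i-u_jv_{j^+})=0$. Since $\partial_c(uv)=0$, there are numbers $H_R$ with
$u_kv_k=H_{R(k)}-H_{L(k)}$. The summand is then the value of $H$ on the region below the
crossing minus its value on the region above. Along the boundary of a region, the corners where both edges point
into the crossing alternate with those where both point out. So each region is below a
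crossing as often as it is above one, and the sum vanishes.
\rtb

\subsection{The arc and its slope}

\noindent\underline{Proof of Lemma \ref{arclem}.}
The group $SU(2)$ acts on the Riemann sphere, with $e^{\bi\theta}$ acting as
multiplication by $t=e^{2i\theta}$. A nearby conjugate of $e^{\bi\theta}$ is determined by
its fixed point $p$ near $0$. It sends $\zeta$ to $\zeta'$, where
\[
\frac{\zeta'-p}{1+\bar p\zeta'}=t\,\frac{\zeta-p}{1+\bar p\zeta}.
\]
Let $p_k$ be the fixed point of $x_k$. The representations near $\alpha_0$ which are
diagonal on $\mu$ correspond to the solutions $(\theta,p)$ near $(\theta_0,0)$ of
\begin{equation}\label{wirteqn}
(\sB p)_j=0,\qquad(\sB p)_{2n+1}=0,\qquad
(\sB p)_i=\frac{\bar p_j(p_i-p_j)(p_i-p_{i^+})}{1+\bar p_jp_i}.
\end{equation}
The circle acts on these equations by rotating $p$.

Use the implicit function theorem to solve the components of \eqref{wirteqn} in the image of
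$\sB(a)$. This gives $p=zu+O\big(|z|(|t-a|+|z|^2)\big)$, analytic in $(\theta,z)$ and
equivariant. One complex equation remains, the pairing of \eqref{wirteqn} with $v$. By
equivariance it has the form $z\,G(\theta,r)=0$, with $G$ analytic and $r=|z|^2$. Since
$u_i-u_{i^+}=(1-a^{-\eps})D$,
\[
G=-\Pi\,\frac{t-a}{a}-\Xi\,r+O\big((|t-a|+r)^2\big).
\]
The equation $\mathrm{Im}(G/\Pi)=0$ defines an analytic function $\theta=\theta(r)$. The theorem of
Frohman and Klassen \cite{FK} says that $\alpha_0$ is a limit of non-abelian
$SU(2)$-representations. So the analytic function $\mathrm{Re}(G/\Pi)(\theta(r),r)$ has zeros
accumulating at $r=0$, and it vanishes identically. This constructs $\alpha_z$, proves
(1) and (3), and gives
\begin{equation}\label{thetaeqn}
2i\,\theta'(0)=-\Xi/\Pi .
\end{equation}

The longitude fixes $0$ with multiplier $e^{2i\varphi}$. The map $x_j^{\eps}$ sends $p_{i^+}$
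to $p_i$, with derivative $t^{\eps}(1+\bar p_jp_i)^2/(1+\bar p_jp_{i^+})^2$. By the chain rule,
$e^{2i\varphi}=1+2\Lambda r+O(r^2)$. By Lemma \ref{idlem},
\begin{equation}\label{phieqn}
2i\,\varphi'(0)=2\Lambda=-2(1-a)\Pi\neq0 .
\end{equation}
\rtb

\begin{theorem}\label{slopethm}
Diagram \ref{master} commutes. That is, $s_K(a)=2\,\theta'(0)/\varphi'(0)$.
\end{theorem}

\pf Near $t=a$ we have $g_{kl}=-a\,u_kv_l/\big((t-a)\Pi\big)+O(1)$. Only the quadratic terms of
\eqref{rhoeqn} contribute to the double pole. With $u_kv_l$ in place of $g_{kl}$, those
at the crossing $c$ add up to $Q_c$. Hence $s_K(a)=Q/\Pi^2$. By \eqref{thetaeqn},
\eqref{phieqn} and Lemma \ref{idlem}, this equals $2\,\theta'(0)/\varphi'(0)$.
\rtb

\begin{example}
The trefoil has crossings $(1,1,4)$, $(1,5,2)$, $(1,3,6)$, and $a^2-a+1=0$. We may take
$u=(0,a,a,1,1,0,0)$, and then $v=-(0,0,1-a,1,1,a,0)$. So $\Pi=a-2$, $Q=a-1$ and
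$s_K(a)=-1/3$. This agrees with the familiar fact that the arc of the trefoil satisfies
$d\varphi=-6\,d\theta$.
\end{example}

\section{Lattice connections}\label{latsect}

From now until the end of Section \ref{extsect}, fix $K$, $J$, $W$ and $a$ as in Theorem \ref{extthm}.

\subsection{The double}

A locally flat concordance has a normal bundle \cite[\S9.3]{FQ}. So $W$ is a compact
topological $4$-manifold, and the inclusions of both knot exteriors are homology
equivalences. Let $X$ be the union of two copies of $W$ along the exterior of $J$.
Then $X$ has the homology of a circle, and
\[
Y=\partial X=E\cup(\Tor\times I)\cup E,\qquad \Tor=\partial E .
\]
The groups $H_1(Y)\cong H_1(X)\cong\Zset$ are generated by $\mu$. Exchanging the two copies of $W$ reverses the orientation of $X$ and fixes $\mu$.

Triangulate $Y$, using the same triangulation on both copies of $E$ and a product
triangulation on $\Tor\times I$. A compact topological manifold has the homotopy
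type of a finite complex \cite{KS}. So we may replace $X$, up to homotopy equivalence
relative to $Y$, by a finite simplicial complex containing $Y$. Order its vertices, and fix a
$4$-chain $[X]$ representing the fundamental class, with $\partial[X]=[Y]$. Poincar\'e duality
holds with all local coefficients.

\subsection{Curvature}

A {\bf connection} $A$ assigns an element $A_{01}\in SU(2)$ to each oriented edge $(w_0,w_1)$, with
$A_{10}=A_{01}^{-1}$. Its {\bf curvature} is the $\fg$-valued $2$-cochain
\[
F(w_0,w_1,w_2)=\log(A_{01}A_{12}A_{20}).
\]
This is defined and analytic near the {\bf flat} connections, for which $F=0$. For
$\fg$-valued cochains $f,g$ of degrees $k,l$ put
\begin{align*}
(d_Af)(w_0,\ldots,w_{k+1})&=\mathrm{Ad}(A_{01})f(w_1,\ldots,w_{k+1})
+\sum_{m\geq1}(-1)^mf(\ldots,\widehat{w}_m,\ldots),\\
(f\cup g)(w_0,\ldots,w_{k+l})&=\big\langle f(w_0,\ldots,w_k),\ \mathrm{Ad}(A_{0k})\,g(w_k,\ldots,w_{k+l})\big\rangle .
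\end{align*}
When $A$ is flat, these are the differential and cup product of the local system $\fg_A$.
We fix Euclidean norms on cochains by summing over simplices.

\begin{lemma}\label{calclem}
Near the flat connections the following estimates hold uniformly. In (3), $A$ moves along a path, and $\delta$ is
the $1$-cochain $\dot A_{01}A_{01}^{-1}$.
\begin{enumerate}
\item $d_AF=O(|F|^2)$.
\item $d(f\cup g)=d_Af\cup g+(-1)^kf\cup d_Ag+O(|F||f||g|)$.
\item $\dot F=d_A\delta+O(|F||\delta|)$.
\end{enumerate}
\end{lemma}

\pf Each statement concerns one simplex at a time, and is unchanged by a fixed gauge
transformation. Choose the gauge in which $A$ is $1$ on the edges at the first vertex. Then
$A=1+O(|F|)$ on the whole simplex, and $F=d(\log A)+O(|F|^2)$. The statements follow by
comparison with the trivial connection.
\rtb

\subsection{The boundary condition}

Choose a maximal tree in $E$ containing a maximal tree in $\Tor$. Then $\alpha_z$ determines a
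flat connection on $E$ which is $1$ on the tree. On $\Tor$ it is $\exp(\bi\,\xi_0(P(r)))$. Here $\xi_0(P)$
denotes the real cocycle which vanishes on the tree and has periods $P\in\Rset^2$ on $(\mu,\lambda)$.

Let $\xi(P)$ be the pullback of $\xi_0(P)$ to $\Tor\times I$. For $x\in\Rset^2$ choose a
cochain $\xi_1(x)$ on $\Tor\times I$, linear in $x$, which equals $0$ on the bottom and $\xi_0(x)$
on the top. Put $\kappa(x)=d\xi_1(x)$. This is a cocycle vanishing on both ends, and we extend
it by zero to $Y$. It represents the image of $x$ under the isomorphism
$H^1(\Tor)\cong H^2(\Tor\times I,\partial)$. So $\kappa$ is injective, and
\begin{equation}\label{deteqn}
\big\langle \xi(P)\cup\kappa(x)+\kappa(x)\cup\xi(P),\,[Y]\big\rangle=\pm2\det(P,x).
\end{equation}

\begin{definition}
Let $\beta(z,z')$ be the connection on $Y$ given by $\alpha_z$ on the first copy of $E$, by
$\alpha_{z'}$ on the second, and by
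\[
\exp\big(\bi\,(\xi(P(r))+\xi_1(x))\big),\qquad x=P(r')-P(r),
\]
on $\Tor\times I$, where $r=|z|^2$ and $r'=|z'|^2$. Its curvature is $\bi\,\kappa(x)$.
\end{definition}

Choose a forest of edges which joins each vertex outside $Y$ to $Y$ by a unique path. Let
$N$ be the number of edges lying neither in $Y$ nor in the forest.

\begin{definition}
Let $\cA$ be the space of connections on $X$ which equal $1$ on the forest and equal some
$\beta(z,z')$ on $Y$. Let $R\subset\cA$ be the set of flat connections with $z=z'=0$.
\end{definition}

Thus $\cA$ is the product of two discs and $SU(2)^N$, an analytic manifold of dimension $3N+4$.
The circle acts on it. The fixed set is the $N$-torus of diagonal connections with
$z=z'=0$, and the action is free elsewhere.

The set $R$ is compact and real algebraic. Since $H^1(X;S^1)\cong H^1(Y;S^1)$ and $H^1(X,Y;S^1)=0$, it contains
exactly one fixed point $A_0$. Let $R_0$ be the connected component of $A_0$ in $R$. It is invariant, compact,
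and open in $R$.

\subsection{The curvature is isotropic}

The curvature of a connection in $\cA$ lies in the space $\widehat\cC$ of $2$-cochains $f$ with
$f|_Y=\bi\,\kappa(x)$ for some $x=x(f)\in\Rset^2$. Let $\cC\subset\widehat\cC$ be the subspace on which $x(f)$
is a multiple of the tangent vector $P'(0)$. Define a bilinear form on $\Rset^2$, and quadratic forms on
$\widehat\cC$, by
\begin{align*}
b(x',x)&=\big\langle\xi_1(x')\cup\kappa(x)+\kappa(x)\cup\xi_1(x'),\,[\Tor\times I]\big\rangle,\\
q_A(f)&=\langle f\cup f,[X]\rangle,\qquad \tq_A(f)=q_A(f)-\tfrac12\,b(x(f),x(f)).
\end{align*}

\begin{lemma}\label{isolem}
Let $A_m\in\cA$ be non-flat connections converging to $A\in R$, and suppose that
$F(A_m)/|F(A_m)|$ converges to $f$. Then
\[
f\in\cC,\qquad d_Af=0,\qquad \tq_A(f)=0 .
\]
\end{lemma}

\pf Since $P'(0)\neq0$, the direction of a chord $P(r')-P(r)$ tends to that of $P'(0)$ as
$r,r'\to0$. So $f\in\cC$. Lemma \ref{calclem}(1) gives $d_Af=0$.

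Suppose that $|\tq_A(f)|>c>0$. Then $A$ lies in the closure of the semianalytic set on which
$|\tq_A(F)|>c|F|^2$. By the curve selection lemma \cite{Lo}, there is an analytic path $A(\tau)$
with $A(0)=A$ which lies in this set for $\tau>0$. Along it $F=\tau^kf_0+O(\tau^{k+1})$, with
$k\geq1$ and $f_0\neq0$, and $|\tq_A(f_0)|\geq c|f_0|^2$. We show that $\tq_A(f_0)=0$, which is a contradiction.

By Lemma \ref{calclem} and Stokes' formula,
\begin{align*}
\frac{d}{d\tau}\,q_{A(\tau)}(F)
&=\langle d_{A(\tau)}\delta\cup F+F\cup d_{A(\tau)}\delta,\,[X]\rangle+O(|F|^2)\\
&=\langle\delta\cup F+F\cup\delta,\,[Y]\rangle+O(|F|^2).
\end{align*}
The curvature vanishes on both copies of $E$. On $\Tor\times I$ we have $F=\bi\,\kappa(x)$ and
$\delta=\bi\,(\dot r\,\xi(P'(r))+\xi_1(\dot x))$. By \eqref{deteqn}, the boundary term is
\[
\pm2\,\dot r\,\det\big(P'(r),\,P(r')-P(r)\big)+b(\dot x,x).
\]
The determinant is $O(|r'-r|^2)$. This is $O(|F|^2)$, because $P'(0)\neq0$ and $\kappa$ is injective. Therefore
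\[
\frac{d}{d\tau}\,q_{A(\tau)}(F)=b(\dot x,x)+O(\tau^{2k}).
\]
The coefficients of $\tau^{2k-1}$ give $2k\,q_A(f_0)=k\,b(x(f_0),x(f_0))$. That is, $\tq_A(f_0)=0$.
\rtb

\begin{remark}
This is where the doubling is used. If the two ends lay on different arcs, then the area
between the arcs would appear in place of a negligible determinant.
\end{remark}

\section{Halving the curvature}\label{halfsect}

\subsection{Counting equations}

For $A\in R$ let $\cZ_A$ be the kernel of $d_A$ on $\cC$. Let $n_+(A)$ be the largest dimension of a
subspace of $\cZ_A$ on which $\tq_A\geq0$. Define $n_-(A)$ in the same way with $\tq_A\leq0$.

Let $\cZ_A^0\subset\cZ_A$ be the space of cocycles which vanish on $Y$. On it, $\tq_A$ is the pullback of the intersection form of
$H^2(X,Y;\fg_A)$. Let $h^+$ and $h^-$ be the positive and negative indices of that form.

\begin{lemma}\label{indlem}
$n_+(A)=\dim\cZ_A^0-h^-$ and $n_-(A)=\dim\cZ_A^0-h^+$.
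\end{lemma}

\pf This is clear if $\cZ_A=\cZ^0_A$. Otherwise $\cZ_A$ is spanned by $\cZ_A^0$ and one cochain $f$ with
$x(f)=P'(0)$.

Let $\gamma$ be a real cocycle on $Y$ with $\gamma(\mu)=1$, extended by zero to a cochain on
$X$. Since $A$ is diagonal on $Y$, the cocycle $g=d_A(\bi\gamma)$ lies in $\cZ_A^0$. By Stokes' formula, $g$ is orthogonal to
$\cZ_A^0$. By Stokes' formula and \eqref{deteqn},
\[
\langle g\cup f+f\cup g,[X]\rangle=\pm2\det\big((1,0),P'(0)\big)=\pm2\varphi'(0)\neq0 .
\]
So $\cZ_A$ is the orthogonal sum of a hyperbolic plane and $\cZ_A^0/\Rset g$. In passing from $\cZ_A^0$ to $\cZ_A$, the
dimension and both indices therefore increase by one.
\rtb

\begin{lemma}\label{sumlem}
$n_+(A)+n_-(A)=6N+4$ for every $A\in R$.
\end{lemma}

\pf Write $h^k(\cdot)$ for dimensions of cohomology with coefficients in $\fg_A$. Let $\nu$ be the
dimension of the kernel of $H^2(X,Y)\to H^2(X)$. By duality this kernel is the radical of the intersection
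form, so $h^2(X,Y)=\nu+h^++h^-$.

The space of relative $1$-cochains modulo coboundaries has dimension $3N$. Hence the relative coboundaries in degree
two have dimension $3N-h^1(X,Y)$. Lemma \ref{indlem} now gives
\begin{equation}\label{sumeqn}
n_++n_-=6N-2h^1(X,Y)+h^2(X,Y)+\nu .
\end{equation}
The pair $(X,Y)$ has Euler characteristic zero. With duality, this says
\[
-h^1(X,Y)+h^2(X,Y)-h^1(X)+h^0(X)=0 .
\]
The exact sequence of the pair says
\[
h^0(X)-h^0(Y)+h^1(X,Y)-h^1(X)+h^1(Y)-\nu=0 .
\]
Subtracting, and substituting in \eqref{sumeqn}, we get $n_++n_-=6N+h^1(Y)-h^0(Y)$.

On $Y$ the local system is $\Rset\oplus\Cset_a$. The first summand contributes one to each of $h^0(Y)$ and
$h^1(Y)$. The second is acyclic on $\Tor$, and $H^1(E;\Cset_a)\cong\Cset$ because $a$ is a simple root.
So it contributes nothing to $h^0(Y)$ and four to $h^1(Y)$.
\rtb

For positive numbers $\sigma$ and $M$, and any $A\in\cA$, consider the quadratic form on $\cC$ given by
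\[
Q_A(f)=\tq_A(f)+\sigma|f|^2-M|d_Af|^2 .
\]

\begin{lemma}\label{formlem}
We have $n_+=3N+2$ on $R_0$. Moreover $\sigma$ and $M$ can be chosen so that, for all $A\in R_0$, the form
$Q_A$ is non-degenerate and has positive index $3N+2$.
\end{lemma}

\pf Let $A\in R$. Choose a subspace of $\cZ_A$ of dimension $n_+(A)$ on which $\tq_A\geq0$. The form $Q_A$ is positive
definite on it, for all $\sigma$ and $M$. So
\begin{equation}\label{poseqn}
\text{the positive index of $Q_A$ is at least $n_+(A)$.}
\end{equation}

Next take a maximal subspace of $\cZ_A$ on which $\tq_A$ is negative definite, and add to it a complement of
$\cZ_A$ in $\cC$. The sum has codimension $n_+(A)$. If $\sigma$ is small enough, and then $M$ is large enough, $Q_A$ is negative
definite on this sum. The same then holds for $Q_{A'}$, for all $A'$ near $A$. It continues to hold if $\sigma$
is decreased or $M$ is increased.

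Comparing with \eqref{poseqn} at $A'$, we find that $n_+(A')\leq n_+(A)$ for all $A'\in R$ near $A$. The same argument
with $-\tq$ gives $n_-(A')\leq n_-(A)$. By Lemma \ref{sumlem}, both functions are locally constant on $R$.

The reflection of $X$ preserves the local system of $A_0$ and reverses the orientation. So $h^+=h^-$ at $A_0$.
By Lemmas \ref{indlem} and \ref{sumlem}, $n_+=3N+2$ at $A_0$, and hence on $R_0$.

Since $R_0$ is compact, there is one choice of $\sigma$ and $M$ for which every $Q_A$, with $A\in R_0$, is negative
definite on a subspace of codimension $3N+2$. Together with \eqref{poseqn}, this proves the lemma.
\rtb

\subsection{The half equation}

Fix such $\sigma$ and $M$. Let $O$ be an invariant open neighbourhood of $R_0$ in $\cA$, with $O\cap R=R_0$, on which
$Q_A$ is non-degenerate with positive index $3N+2$. The positive and negative eigenspaces of $Q_A$ give an equivariant
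splitting
\[
O\times\cC=\cE^+\oplus\cE^-,\qquad \mathrm{rank}\,\cE^+=3N+2 .
\]

\begin{definition}
Project $F(A)$ orthogonally from $\widehat\cC$ to $\cC$, and let $F^+(A)$ be the component of the result in $\cE^+_A$.
This is a smooth equivariant section of $\cE^+$.
\end{definition}

\begin{lemma}\label{flatlem}
If $O$ is small enough, then the zeros of $F^+$ are exactly the flat connections in $O$.
\end{lemma}

\pf Otherwise there are non-flat zeros $A_m$ converging to some $A\in R_0$. Pass to a subsequence along which
$F(A_m)/|F(A_m)|$ converges to a unit vector $f$. By Lemma \ref{isolem}, $f\in\cZ_A$ and $\tq_A(f)=0$. So
$Q_A(f)=\sigma>0$. But $f\in\cC$ has no component in $\cE_A^+$, so $Q_A(f)<0$.
\rtb

\begin{lemma}\label{fixlem}
The derivative of $F^+$ at $A_0$ maps the circle-invariant part of $T_{A_0}\cA$ isomorphically onto the circle-invariant
part of $\cE^+_{A_0}$.
\end{lemma}

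\pf At $A_0$, all the spaces and forms above split according to $\fg=\Rset\oplus\Cset_a$, and the invariant
parts are the real ones. We have $H^1(X,Y;\Rset)=H^2(X,Y;\Rset)=0$. So $d$ maps the invariant tangent vectors, which form a space of
dimension $N$, isomorphically onto the real relative $2$-cocycles.

The proof of Lemma \ref{indlem} applies to the real part alone, and shows that it contributes $N$ to $n_+(A_0)$. The bound
\eqref{poseqn} holds for each of the two parts, and is an equality for their sum. So the invariant part of $\cE_{A_0}^+$ has
dimension $N$.

If $\delta\neq0$ is an invariant tangent vector, then $d\delta$ is a non-zero relative coboundary. So
$Q_{A_0}(d\delta)=\sigma|d\delta|^2>0$, and $d\delta\notin\cE_{A_0}^-$. Thus the map is injective.
\rtb

\section{The extension theorem}\label{extsect}

\subsection{The parity argument}

\begin{lemma}\label{parlem}
There is a sequence of flat connections in $\cA$, all with $z\neq0$, which converges to a point of $R_0$.
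\end{lemma}

\pf A flat connection has $P(r')=P(r)$, so $|z|=|z'|$. If the lemma is false, we may therefore shrink $O$ so that
its only flat connections are those of $R_0$. By Lemma \ref{flatlem}, the zero set of $F^+$ is then the
compact set $R_0$. It contains exactly one fixed point, namely $A_0$.

We perturb $F^+$ equivariantly, inside a compact invariant neighbourhood of $R_0$ and by so little that no zeros appear on
its frontier. By Lemma \ref{fixlem}, the derivative at $A_0$ is the sum of an isomorphism $\Rset^N\to\Rset^N$ and an
equivariant map
\[
\Cset^{N+2}\longrightarrow\Cset^{N+1},
\]
where the circle acts with weight one on both sides. In an equivariant chart, add to $F^+$ a small complex linear function of the
coordinates $\Cset^{N+2}$, cut off away from $A_0$, which makes this map surjective. The section is unchanged on the fixed set.
It is now transverse to zero near $A_0$, where its zero set is a disc rotated about $A_0$.

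All the other zeros lie where the action is free. There the section descends to the quotient manifold, and a further small
perturbation, supported away from the fixed set, makes it transverse.

The zero set is now a closed manifold of dimension $(3N+4)-(3N+2)=2$. The circle acts on it freely, except for one fixed point
with a rotated disc as neighbourhood. The quotient is a compact $1$-manifold with exactly one boundary point. This is impossible.
\rtb

\subsection{Proof of Theorem \ref{extthm}}

A flat connection in $\cA$ gives a representation of $\pi_1X$, and so of $\pi_1W$, which restricts to $\alpha_z$ on the
first copy of $E$. By Lemma \ref{parlem}, $\alpha_z$ therefore extends over $W$ for a sequence of non-zero $z$ tending to zero.

Consider the $SU(2)$-representations of $\pi_1W$ which are diagonal on $\mu$ and whose restrictions to $E$ lie in a
small ball about $\alpha_0$. The traces which they assign to $\lambda$ form a semialgebraic subset of $\Rset$. This subset contains
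a sequence increasing to $2$, so it contains an interval $(2-\eta,2)$. By Lemma \ref{arclem}, this trace determines $|z|$, and
hence $\alpha_z$ up to conjugacy. This proves (1).

Now suppose that $a$ is a simple root of $\Delta_J$. Restrict to the exterior of $J$, in the middle of $X$. The restrictions of the points of $R_0$
form a connected set of representations with $\mu\mapsto e^{\bi\theta_0}$ and $\lambda\mapsto1$. This set contains the abelian
one. By Lemma \ref{arclem} for $J$, the abelian one is isolated among representations with these peripheral values. So every
point of $R_0$ restricts to it.

The connections of Lemma \ref{parlem} therefore restrict to representations of the group of $J$ which converge to the abelian
one. They are non-trivial on $\lambda$, so they lie on the arc of $J$. Thus the two arcs in the $(\theta,\varphi)$-plane share a
sequence of points converging to $(\theta_0,0)$. Each arc is the graph of an analytic function of $\varphi$ over an interval ending
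at $0$. So the two germs coincide, which proves (2).
\rtb

\section{Concordance}

\subsection{The $A$-polynomial}

\noindent\underline{Proof of Corollary \ref{Acor}.}
Restriction from the $SL_2(\Cset)$ character variety of $\pi_1W$ to that of $K$ is a regular map defined over $\Qset$. Its
image is constructible and Galois invariant. By Theorem \ref{extthm}, it contains infinitely many points of the curve $\cX_a$,
which is irreducible over $\Qset$. So it contains all but finitely many.

The peripheral eigenvalues of $\cX_a$ sweep out a plane curve. Since $\varphi'(0)\neq0$, this is not the curve on which the
longitude has eigenvalue $1$. The peripheral subgroups of $K$ and $J$ coincide in $\pi_1W$. So all but finitely many points
of the plane curve come from representations of the group of $J$. By the definition of the $A$-polynomial \cite{CCGLS}, the curve is
part of its zero set for $J$.
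\rtb

\subsection{The volume}

\noindent\underline{Proof of Corollary \ref{volcor}.}
We use Thurston's hyperbolic Dehn surgery theorem \cite{Th}. The character in question is a smooth point of the character variety. It is
the limit of the distinct characters of lifts of the holonomies of closed hyperbolic fillings $K(\gamma_m)$, whose volumes tend to
$\mathrm{vol}(K)$. These characters are irreducible, and lie on $\cX_a$ for large $m$. By Corollary \ref{Acor}, the corresponding representations
extend over $W$ for large $m$.

After conjugation they converge to a faithful representation. So each non-trivial element of $\pi_1E$ survives in one of them, and
hence in $\pi_1W$. This proves (1).

Projectivised, the $m$th extension kills the slope $\gamma_m$. So it extends over the cobordism
$W\cup(D^2\times S^1\times I)$ from $K(\gamma_m)$ to $J(\gamma_m)$. The volume of a $PSL_2(\Cset)$-representation of a closed
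$3$-manifold is the value of a cohomology class on the fundamental class, so it is the same at both ends. It is at most $v_3$ times the simplicial
volume, where $v_3$ is the volume of the regular ideal tetrahedron. Simplicial volume does not increase under Dehn filling
\cite[Chapter 6]{Th}. Hence
\[
\mathrm{vol}\,K(\gamma_m)\ \leq\ v_3\,\|J(\gamma_m)\|\ \leq\ \mathrm{vol}(J).
\]
Letting $m\to\infty$ proves (2).

By (2), any two knots of this kind in one concordance class have the same volume. There are only finitely many hyperbolic
$3$-manifolds of a given volume \cite{Th}, and knots are determined by their complements \cite{GL}.
\rtb

\subsection{The two-loop line}

\noindent\underline{Proof of Theorem \ref{mainthm}.}
Let $a$ be a root of $f$ on the unit circle. It is a simple root of both $\Delta_K$ and $\Delta_J$. By Theorem \ref{extthm}(2), the
arcs of $K$ and $J$ at $a$ have the same germ in the $(\theta,\varphi)$-plane, and so the same slope. By Theorem \ref{slopethm},
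$s_K(a)=s_J(a)$.

Each side is the value at $a$ of a rational function with rational coefficients. So the equality holds at every root of $f$. If
$\Delta_K=\Delta_J$ is irreducible, it says that $\rho_K-\rho_J$ vanishes at all the roots of $\Delta_K$.
\rtb

\end{document}
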